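\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Two-term asymptotics for anisotropic polyhedra]{Two-term Weyl asymptotics for anisotropic elastic polyhedra, and a counterexample for general systems}
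\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two-term Weyl law for the eigenfrequencies of an anisotropic elastic polyhedron or polycrystal with free or clamped faces. The body is any Lipschitz polyhedron. The material may be any cubic crystal, or any crystal outside a proper algebraic set of elasticity tensors. Acoustic axes and nonconvex slowness surfaces are allowed, and nothing is assumed about periodic or dead-end rays. This follows from a theorem on second-order systems with piecewise constant coefficients in any dimension, which also covers polyhedral electromagnetic cavities. Its condition on the symbol is that the irreducible factors of the characteristic polynomial are squarefree at zero frequency. Under this condition, Hensel's lemma shows that periodic branching rays form a null set. A flux balance then makes the semiclassical measures of the outgoing and incoming resolvent kernels mutually singular, which excludes eigenvalue clusters. The condition cannot be omitted: using B\'ezout matrices, we construct a strongly elliptic Dirichlet problem on a polygon, with piecewise constant coefficients, whose counting function has no second asymptotic term.
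\end{abstract}

\maketitle

\section{The problem and the results}

The free vibrations of an elastic body $\OO\subset\R^d$ with elasticity tensor $C$ and density $\rho$ solve
\begin{equation}\label{eq:elastic}
-\dv\big(C\varepsilon(u)\big)=\lambda^2\rho u\quad\text{in }\OO ,
\end{equation}
with zero displacement or zero traction on the boundary. Here $\varepsilon(u)$ is the symmetric gradient. Let $N(\lambda)$ be the number of eigenfrequencies in $[0,\lambda]$, counted with multiplicity. Its leading term goes back to Weyl \cite{W}. The question is whether
\begin{equation}\label{eq:main}
N(\lambda)=c_0\lambda^d+c_1\lambda^{d-1}+o(\lambda^{d-1}),\qquad\lambda\to\infty .
\end{equation}

For isotropic media the value of $c_1$ is known \cite{DMO,SV,CFLV}, but the general validity of \eqref{eq:main} is recorded as open in \cite[\S1]{CFLV}. Vassiliev \cite{V84} proved \eqref{eq:main} for systems whose symbol has eigenvalues of constant multiplicity, provided that the dead-end and the absolutely periodic branching rays form null sets. His note \cite{V86} admits piecewise smooth boundaries and verifies the two dynamical conditions in cases such as the isotropic square; see \cite[\S1]{CFLV}.

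Crystals lie outside this theory. In an anisotropic cubic crystal, for example, the two shear speeds coincide along the cube axes and differ in a general direction. The slowness surface of a crystal need not be convex, so rays reflected by flat faces can focus. We prove \eqref{eq:main} for polyhedral crystals. We also show that, for more general systems, such focusing can destroy \eqref{eq:main}.

\subsection{Systems on polyhedra}
Let $d\ge2$ and let $\mathcal Z$ be a finite family of affine hyperplanes in $\R^d$. Let $\Omega$ be the union of some bounded components $\Omega_j$ of their complement, called \emph{cells}. The relatively open $(d-1)$-dimensional faces of the cells are called \emph{facets}. After subdivision, any finite union of polytopes has this form up to a null set.

For each cell fix a matrix $L_j(\xi)$ with $m$ columns, linear in $\xi$ and injective for real $\xi\ne0$. Put $Lu=L_j(\nabla)u$ in $\Omega_j$ and $a_j(\xi)=L_j(\xi)^*L_j(\xi)$. The polynomial matrix $a_j$ is extended to complex $\xi$. Let $A$ be the operator in $L^2(\Omega;\CC^m)$ of the form $\|Lu\|^2$ on a space $\V$, which carries the boundary and transmission conditions. Put $P=A^{1/2}$ and $N(\lambda)=\Tr\one_{[0,\lambda]}(P)$. Functions are extended by zero outside $\Omega$. We assume:
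\begin{itemize}
\item[(V1)] $\V$ is complete in the norm $\|u\|+\|Lu\|$, contains $C_c^\infty(\Omega;\CC^m)$, and is stable under multiplication by Lipschitz functions on $\R^d$.
\item[(V2)] Let $B$ be an open ball, and let $g(x)=sx+c$, $s>0$, preserve each hyperplane of $\mathcal Z$ that meets $B$. If $u\in\V$ and both $u$ and $u\circ g$ have compact support in $B$, then $u\circ g\in\V$.
\item[(V3)] $N(\lambda)$ is finite and polynomially bounded.
\end{itemize}
Condition (V2) holds for constant linear conditions on the traces at each facet. Condition (V3) holds if $\V$ embeds in $\bigoplus_jH^s(\Omega_j)$ for some $s>0$. A piecewise constant positive density, scalar or matrix, is absorbed by the substitution $u\mapsto\rho^{1/2}u$.

The bulk coefficient of a cell is $\gamma_j=(2\pi)^{-d}\int\tr\one_{[0,1]}(a_j(\xi))\,d\xi$. Each facet $f$ has a surface coefficient $b_f$, defined in Lemma~\ref{lem:facet} by the problem on one or two half-spaces tangent at $f$. The condition we impose on a symbol $a$ is the following.
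\begin{itemize}
\item[(S)] For every irreducible factor $p\in\CC[\xi,\mu]$ of $\det(\mu-a(\xi))$, the polynomial $p(\xi,0)$ has no repeated factor.
\end{itemize}

\begin{theorem}[two-term law]\label{thm:main}
Assume \textup{(V1)--(V3)}, and put
\[
c_0=\sum_j\gamma_j|\Omega_j|,\qquad c_1=\sum_fb_f|f| .
\]
Then $N(\lambda)=c_0\lambda^d+O(\lambda^{d-1})$. If every $a_j$ satisfies \textup{(S)}, then \eqref{eq:main} holds.
\end{theorem}

Condition (S) holds if $\det a$ is squarefree. It also holds if all eigenvalues of $a$ are quadratic forms. The second case covers scalar transmission problems and isotropic elastic composites in every dimension.

\subsection{Crystals and cavities}
In elasticity $a_j$ is the Christoffel matrix, with entries $\rho^{-1}\sum_{k,l}C_{iki'l}\xi_k\xi_l$. Let $n$ be a unit normal to a facet $f$, let $\eta\in n^\perp$ and $\Im z>0$. For each cell adjacent to $f$ put
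\[
g_j(\eta,z)=\frac1{2\pi}\int_\R\big(a_j(\eta+tn)-z\big)^{-1}dt .
\]
If $f$ is free or is an interface, consider the corresponding half-space or pair of bonded half-spaces at squared frequency $z$. Let $g_f(\eta,z)$ be the matrix that sends a surface force with wave vector $\eta$ on the plane of $f$ to the displacement on that plane. Define
\[
J[g]=\frac1{\pi(2\pi)^{d-1}}\int_{n^\perp}\Im\log\det g(\eta,1+i0)\,d\eta ,
\]
using the branch of the logarithm that is real for $z<0$. For a clamped facet set $J[g_f]=0$.

\begin{theorem}[crystals and polycrystals]\label{thm:crystal}
Let $\OO\subset\R^3$ be a bounded Lipschitz polyhedron made of finitely many bonded polyhedral grains, each with constant density and a constant positive definite elasticity tensor. Let each face be free or clamped. Suppose that each grain satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $\det a(\xi)$ is not divisible by the square of a positive definite quadratic form;
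\item[(b)] it is cubic or isotropic;
\item[(c)] it is hexagonal and, in Voigt notation, $c_{13}+2c_{44}\ne\sqrt{c_{11}c_{33}}$.
\end{enumerate}
Then \eqref{eq:main} holds for \eqref{eq:elastic}, with
\begin{equation}\label{eq:bf}
b_f=J[g_f]-\frac12\sum_{j:\,f\subset\partial\Omega_j}J[g_j].
\end{equation}
Condition \textup{(a)} holds outside a proper algebraic subset of the space of elasticity tensors.
\end{theorem}

\begin{theorem}[cavities]\label{thm:maxwell}
Let $\OO\subset\R^3$ be a bounded Lipschitz polyhedron with perfectly conducting walls, filled with a medium of constant positive definite permittivity and permeability. The counting function of its positive Maxwell eigenfrequencies has an expansion \eqref{eq:main}. In vacuum it equals $|\OO|\lambda^3/(3\pi^2)+o(\lambda^2)$.
\end{theorem}

\subsection{Failure without the algebraic condition}
\begin{theorem}[counterexample]\label{thm:counter}
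There are a polygonal annulus $\OO\subset\R^2$ and a real self-adjoint $4\times4$ system
\[
-\sum_{k,l}\partial_k(C^{kl}\partial_lu)=\lambda^2\rho u\quad\text{in }\OO,\qquad u=0\quad\text{on }\partial\OO,
\]
with the following properties. The matrices $C^{kl}$ and $\rho>0$ are constant on each triangle of a triangulation. The energy is at least $c\|\nabla u\|^2$ on $H^1_0(\OO)$, and \textup{(V1)--(V3)} hold. For some $c>0$ and all large integers $k$,
\begin{equation}\label{eq:cluster}
N(k+1/k)-N(k-1/k)\ge ck .
\end{equation}
Hence \eqref{eq:main} fails for every $c_0,c_1$. The same spectrum is realized by a larger system with constant coefficients on a single triangle, with a constant linear boundary condition on each side.
\end{theorem}

We do not decide \eqref{eq:main} for the exceptional elastic materials that violate (S), and we do not treat curved faces. Sections~\ref{sec:models}--\ref{sec:smooth} prove the expansion after smoothing. Sections~\ref{sec:rays} and~\ref{sec:kernel} exclude clusters. The positive results are completed in Section~\ref{sec:sharp}, and the counterexample is built in Section~\ref{sec:counter}.

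\section{Tangent models and local spectral mass}\label{sec:models}

Multiplying $L$ by a constant, we assume $\|L_j(\xi)\|\le|\xi|$. We write $\Tr_SX=\Tr(\one_SX\one_S)$. Let $Z_k$ be the union of the intersections of hyperplanes of $\mathcal Z$ that have codimension $k$, with $Z_0=\R^d$. Let $Z_k(r)$ be its open $r$-neighborhood. By linear algebra there are $C_0,r_0>0$ such that
\begin{equation}\label{eq:geom}
\begin{gathered}
\text{hyperplanes of $\mathcal Z$ passing within $r\le r_0$ of a point $x$}\\
\text{have a common point within $C_0r$ of $x$.}
\end{gathered}
\end{equation}

For $p\in\R^d$ let $r_p$ be the distance from $p$ to the hyperplanes not containing $p$. Take the elements of $\V$ with compact support in $B(p,r_p)$, together with all their dilates about $p$. Let $\V_p$ be the closure of this space in the norm $\|u\|+\|Lu\|$ on the tangent cone of $\Omega$ at $p$. The form $\|Lu\|^2$ on $\V_p$ defines a homogeneous operator $P_p^2$.

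By (V1) and (V2), the spaces $\V_p$ and $\V$ have the same elements with compact support in $B(p,r_p)$. Contracting about $p$ and applying (V2) shows that $\V_p$ is invariant under every map $x\mapsto sx+c$, $s>0$, that preserves the hyperplanes through $p$. Hence $\V_p$ is locally constant, and so constant, as $p$ moves in a relatively open face of the arrangement. There are therefore finitely many models. We denote the model of a facet by $P_f$. The model of a cell is $P_j=a_j(D)^{1/2}$ on $\R^d$, where $D=-i\nabla$.

\begin{lemma}[locality]\label{lem:local}
Let $G$ be even, continuous and integrable, with $\widehat G$ supported in $[-T,T]$. The kernels of $G(P)$ and $G(P_p)$ vanish for $|x-y|>T$. If the closed $T$-neighborhood of a Borel set $S$ lies in $B(p,r_p)$, then $G(P)\one_S=G(P_p)\one_S$. Likewise $G(P_f)$ agrees with $G(P_j)$ at distance greater than $T$ from the plane of $f$, on the side of $\Omega_j$.
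\end{lemma}

\begin{proof}
Let $\ddot u+Au=0$, and let $\psi(t,x)\ge0$ be bounded and Lipschitz with $\psi_t\le-|\nabla\psi|$. For regular data we may test with $\psi\dot u$, and
\[
\frac d{dt}\int\psi\big(|\dot u|^2+|Lu|^2\big)=\int\psi_t\big(|\dot u|^2+|Lu|^2\big)-2\Re\langle Lu,L(\nabla\psi)\dot u\rangle\le0 .
\]
Thus $\cos tP$ propagates with speed at most one, and so does $\cos tP_p$. While a solution has compact support in a region where two forms agree, it solves both equations. Now use uniqueness and $G(P)=(2\pi)^{-1}\int\widehat G(t)\cos tP\,dt$.
\end{proof}

\begin{lemma}[mass of a unit ball]\label{lem:mass}
There is $C$ such that $\Tr_{B(x,1)}\one_{[0,1]}(P_p)\le C$ for all $x$ and $p$.
\end{lemma}

\begin{proof}
Fix an even Schwartz function $G\ge\one_{[-1,1]}$ with $\widehat G$ supported in $[-1,1]$. If $S$ is bounded and $\epsilon$ is small, then dilation, Lemma~\ref{lem:local} and (V3) give
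\begin{equation}\label{eq:finite}
\Tr_SG(P_p)=\Tr_{p+\epsilon(S-p)}G(\epsilon P)<\infty .
\end{equation}
It therefore suffices to bound $\Tr_{B(y,\epsilon)}G(\epsilon P)$ uniformly for small $\epsilon$.

Among the balls with center $y$ and radii $3\epsilon(2C_0+2)^i$, $0\le i\le\#\mathcal Z+1$, two consecutive ones meet the same hyperplanes. Apply \eqref{eq:geom} to the smaller of the two. This gives a point $p'$ with $|p'-y|\le C\epsilon$ and $B(y,3\epsilon)\subset B(p',r_{p'})$. By locality and dilation, the trace in question is at most $\Tr_{B(p',C+1)}G(P_{p'})$. This number is finite by \eqref{eq:finite}, and it depends only on the face containing $p'$.
\end{proof}

\section{Spectral-window estimates near faces and edges}\label{sec:windows}

For a function $G$ on $[0,\infty)$ put
\[
E_k(G,r)=\sum_{n\ge0}(1+n)^{d-1}\Big(r+\frac1{1+n}\Big)^k\sup_{[n,n+1]}|G| .
\]
On a cone, homogeneity turns a bound for the cumulative spectral mass into a bound for spectral windows. This device appears in \cite[Section~5.1]{Pa} for the Dirichlet-to-Neumann operator. We apply it with smooth weights, since our spectral densities may be unbounded at reentrant edges.

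\begin{lemma}[windows on a cone]\label{lem:cone}
Let $E$ be an affine subspace of codimension $k$ through $p$. For $0<r\le R$ let $S=\{|x-p|<R,\ \dist(x,E)<r\}$. Then $\Tr_S|G|(P_p)\le C_RE_k(G,r)$.
\end{lemma}

\begin{proof}
Take $p=0$, and let $\mathfrak m$ be the measure $S'\mapsto\Tr_{S'}\one_{[0,1]}(P_p)$. Choose a smooth $\vartheta\ge0$ equal to one on $[0,1]$ and to zero beyond $2$. Put $\chi(x)=\vartheta(|x|/R)\,\vartheta(\dist(x,E)/r)$, so that $|x\cdot\nabla\chi|\le C$. By dilation,
\[
\Tr\big(\chi^{1/2}\one_{[0,\tau]}(P_p)\chi^{1/2}\big)=\int\chi(x/\tau)\,d\mathfrak m(x).
\]
The derivative in $\tau$ is at most $C\tau^{-1}\mathfrak m(\tau\operatorname{supp}\chi)$. For $\tau\ge1$, the set $\tau\operatorname{supp}\chi$ is covered by $C_R\tau^d(r+1/\tau)^k$ unit balls. Apply Lemma~\ref{lem:mass} and integrate over $[n,n+1]$. The interval $[0,1]$ is covered by Lemma~\ref{lem:mass} directly.
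\end{proof}

\begin{proposition}[windows on the polyhedron]\label{prop:window}
For $k=0,1,2$ and $0<r\le1$,
\begin{equation}\label{eq:window}
\Tr_{Z_k(r)}|G|(P)\le CE_k(G,r).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to bound the trace of $\one_{[n,n+1]}(P)$ by $C(1+n)^{d-1}(r+(1+n)^{-1})^k$. Cover $\overline\Omega$ by finitely many balls $B(p,r_p/2)$, and let $T$ be a quarter of the least $r_p$ that occurs. Choose a Schwartz function $\phi\ge\one_{[0,1]}$ with $\widehat\phi$ supported in $[-T,T]$. Then $\one_{[n,n+1]}(\tau)\le\phi(\tau-n)+\phi(-\tau-n)$. On each ball, Lemma~\ref{lem:local} replaces $P$ by $P_p$ in this majorant.

If $r\le T$, only the subspaces of $Z_k$ through $p$ come within $r$ of $B(p,r_p/2)$. Lemma~\ref{lem:cone} and the rapid decay of $\phi$ then give the bound. For $r>T$ it follows from the case $k=0$.
\end{proof}

\section{The smoothed counting function}\label{sec:smooth}

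\subsection{The coefficient of a facet}
Let $G$ be an even Schwartz function. The trace of $G(P_j)$ per unit volume is
\[
e_j(G)=\gamma_j\int_0^\infty G(\tau)\,d(\tau^d).
\]
The measure $S\mapsto\Tr_SG(P_f)$ has a density that depends only on the signed distance $s$ to the plane of $f$. Subtract $e_j(G)$ from this density on the side of each adjacent cell $\Omega_j$, and call the result $k_f(s;G)$. On a side with no cell it is zero.

\begin{lemma}\label{lem:facet}
The function $k_f(\cdot\,;G)$ is integrable, and there is a constant $b_f$ such that
\[
e_f(G):=\int_\R k_f(s;G)\,ds=b_f\int_0^\infty G(\tau)\,d(\tau^{d-1}).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:mass} and dilation bound the integral of $|k_f(\cdot\,;G)|$ over any unit interval by $C\sup(1+|\tau|)^{d+1}|G(\tau)|$. If $\widehat G$ is supported in $[-T,T]$, then $k_f(s;G)=0$ for $|s|>T$. A dyadic decomposition of $\widehat G$ therefore shows that $k_f$ is integrable and that $e_f$ defines an even tempered distribution. Dilation gives $e_f(G(\cdot/t))=t^{d-1}e_f(G)$, so this distribution is homogeneous of degree $d-2>-1$. It is thus a multiple of $|\tau|^{d-2}$.
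\end{proof}

\subsection{Removal of the edges}
\begin{lemma}\label{lem:trace}
If $G$ is an even Schwartz function, $\widehat G$ is supported in $[-T,T]$, and $T$ is small, then
\[
\Big|\Tr G(P)-\int_0^\infty G(\tau)\,d(c_0\tau^d+c_1\tau^{d-1})\Big|\le CE_2(G,T).
\]
\end{lemma}

\begin{proof}
Let $f^T=\{p\in f:\dist(p,Z_2)>5C_0T\}$. By \eqref{eq:geom}, $r_p>4T$ on $f^T$. The slabs $\{p+sn:p\in f^T,\ |s|<2T\}$ are therefore disjoint. On each of them, the trace density of $G(P)$ is that of $G(P_f)$. On $\Omega_j\setminus Z_1(2T)$ it is $e_j(G)$. The rest of $\Omega$ is a set $S\subset Z_2(CT)$. Hence
\[
\Tr G(P)=\Tr_SG(P)+\sum_j|\Omega_j\setminus S|\,e_j(G)+\sum_f|f^T|\,e_f(G).
\]
The first term is $O(E_2(G,T))$ by \eqref{eq:window}. Next, $|S|\le CT^2$ and $|e_j(G)|\le CE_0(G,T)$. Finally $|f\setminus f^T|\le CT$, and $|e_f(G)|\le CE_1(G,T)$ by Lemma~\ref{lem:cone}. Both $T^2E_0$ and $TE_1$ are at most $E_2$.
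\end{proof}

Fix a real even Schwartz function $\phi$ such that $\widehat\phi$ is supported in $[-1,1]$ and equals one near zero. Put $\phi_T(s)=T\phi(Ts)$ and
\[
G_T=\one_{[-\lambda,\lambda]}*\phi_T,\qquad N_T(\lambda)=\Tr G_T(P).
\]

\begin{proposition}\label{prop:smooth}
For all small $T>0$, with $C$ independent of $T$,
\[
\limsup_{\lambda\to\infty}\lambda^{1-d}\big|N_T(\lambda)-c_0\lambda^d-c_1\lambda^{d-1}\big|\le CT .
\]
\end{proposition}

\begin{proof}
Put $T_i=2^{-i}T$ and choose $I$ with $1\le T_I\lambda<2$. Write $G_T=\sum_{i=0}^IG^i$, where $G^i=G_{T_i}-G_{T_{i+1}}$ for $i<I$ and $G^I=G_{T_I}$. The Fourier transform of $G^i$ is supported in $[-T_i,T_i]$, and
\[
|G^i(\tau)|\le C(1+T_i|\tau-\lambda|)^{-d-1},\qquad\tau\ge0 .
\]
In $E_2(G^i,T_i)$, the terms with $n\ge\lambda/2$ sum to at most $CT_i\lambda^{d-1}$. The other terms sum to at most
\[
C(T_i\lambda)^{-3}\big(T_i^2\lambda^d+\lambda^{d-2}\log\lambda\big)\le C(T_i\lambda)^{-1}\lambda^{d-2}\log\lambda .
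\]
Applying Lemma~\ref{lem:trace} to each $G^i$ thus gives a total error $O(T\lambda^{d-1}+\lambda^{d-2}\log\lambda)$. The moments of $\phi$ of positive order vanish, so $\int_0^\infty G_T\,d(\tau^k)=\lambda^k+O_T(1)$ for $k=d$ and $k=d-1$.
\end{proof}

\section{Branching rays}\label{sec:rays}

\subsection{Segments and chains}
The slowness set of a cell is $\Sigma_j=\{\xi\in\R^d:\det(a_j(\xi)-1)=0\}$. Let $\omega_j$ be the measure on $\Sigma_j$ obtained by transporting the measure of the unit sphere radially to each of the $m$ sheets and adding. Null sets in $\Omega_j\times\Sigma_j$ refer to $dx\,d\omega_j$.

Call $\xi\in\Sigma_j$ \emph{regular} if $a_j(\xi)$ has the largest number of distinct eigenvalues attained by $a_j$ on $\R^d$. The other directions lie in a proper algebraic set, so almost every $\xi$ is regular. Near a regular point, the eigenvalue equal to one continues to an analytic function $\mu$ of constant multiplicity, homogeneous of degree two. Put $v=\nabla\mu$. If $\Pi$ is the eigenprojection, then
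\begin{equation}\label{eq:velocity}
v\cdot\xi=2,\qquad\Pi(\partial_\xi a_j)\Pi=v\,\Pi .
\end{equation}

A \emph{segment} $\sigma$ is a maximal interval $\{(x+tv,\xi)\}\subset\Omega_j\times\Sigma_j$, with $\xi$ regular, whose two endpoints lie in facets. Its duration is $\ell(\sigma)>0$. It meets both facets transversally, because $\Omega_j$ is convex. The union $X$ of all segments is open in $\bigcup_j\Omega_j\times\Sigma_j$. It has full measure, since the lines of a fixed direction that meet $Z_2$ cover a null set.

Let $Y$ be the disjoint union of the cotangent bundles of the facets. Let $\pi_-\sigma\in Y$ consist of the initial point of $\sigma$ and the tangential part of $\xi$ there. Define $\pi_+\sigma$ in the same way at the final point. We write $\sigma\to\sigma'$ if $\pi_+\sigma=\pi_-\sigma'$. This allows every reflection, refraction and mode conversion.

For $z,z'\in X$ we write $z'\prec z$ in two cases: $z$ lies later than $z'$ on the same segment, or a finite chain with at least one arrow leads from the segment $\sigma(z')$ to $\sigma(z)$. This relation is transitive. A point $z$ is \emph{periodic} if $z\prec z$. All sets defined by such chains are countable unions of semialgebraic sets, and hence are Borel.

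\subsection{An algebraic nonperiodicity theorem}
\begin{theorem}\label{thm:nonperiodic}
If every $a_j$ satisfies \textup{(S)}, the periodic points form a null set.
\end{theorem}

\begin{proof}
Consider a closed chain $\sigma_0\to\dots\to\sigma_k=\sigma_0$. The segment $\sigma_i$ has momentum $\xi_i$, eigenvalue branch $\mu_i$, velocity $v_i$ and duration $\ell_i$. It starts at a point $x_i$ of a facet contained in $\{x\cdot n_i=h_i\}$, where $|n_i|=1$. Thus $\xi_i-\xi_{i-1}=s_in_i$ for some $s_i\in\R$.

Since $v_i\cdot n_i\ne0$, the implicit function theorem continues the momenta to analytic functions $\Xi_i(\xi)$ on a connected conic neighborhood of $\xi_0$. They are homogeneous of degree one and satisfy
\[
\Xi_0(\xi)=\xi,\qquad\Xi_i-\Xi_{i-1}=s_i(\xi)n_i,\qquad\mu_i(\Xi_i(\xi))=\mu_0(\xi)=:\mu(\xi).
\]
By local uniqueness and second countability, countably many such systems of functions account for all closed chains. Suppose the theorem fails. Then for one of these systems, a set of $\xi_0$ of positive measure belongs to closed chains.

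\emph{Step 1: the action is a multiple of $\sqrt\mu$.}
Put $\mathcal S(\xi)=-\sum_{i=1}^kh_is_i(\xi)$. By analyticity, $\Xi_k(\xi)=\xi$ identically. Fix one of the closed chains, with vertices $x_i$. Summation by parts gives, for all $\xi$,
\[
\mathcal S(\xi)=\sum_{i=0}^{k-1}(x_{i+1}-x_i)\cdot\Xi_i(\xi)=\sum_{i=0}^{k-1}\ell_i\,v_i\cdot\Xi_i(\xi).
\]
At the momentum $\xi_0$ of this chain, $\mathcal S=2\sum\ell_i>0$ by \eqref{eq:velocity}, and $d\mathcal S=(\sum\ell_i)\,d\mu$. Hence $d(\mathcal S/\sqrt\mu)=0$ at $\xi_0$, and on its ray by homogeneity. These rays fill a set of positive measure. It follows that $\mathcal S=c\sqrt\mu$ with $c>0$. In particular, $\mu$ is a square in the field $K$ generated over $\CC$ by $\mu$ and the components of $\Xi_0,\dots,\Xi_k$.

\emph{Step 2: $\mu$ is not a square in $K$.}
For each $i$ we have $p_i(\Xi_i,\mu)=0$ identically, for some irreducible factor $p_i$ of the characteristic polynomial of the relevant cell. This factor is weighted homogeneous, with $\mu$ of weight two. The form $p_i(\cdot,0)$ divides the determinant of the symbol, so it has no real zero other than $0$. Thus, for any real unit vector $n$, the polynomial $t\mapsto p_i(\eta+tn,\mu)$ has the constant leading coefficient $p_i(n,0)\ne0$. By (S), the discriminant of $t\mapsto p_i(\eta+tn,0)$ is a nonzero polynomial in $\eta\in n^\perp$.

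Let $\eta_i$ be the projection of $\Xi_i$ on $n_i^\perp$. For $i\ge1$ it is also the projection of $\Xi_{i-1}$. Since $v_0\cdot n_0\ne0$, the functions $(\eta_0,\mu)$ are local coordinates, and so are algebraically independent. Let $\Bbbk$ be an algebraic closure of $\CC(\eta_0)$. We extend the inclusion $\CC(\eta_0,\mu)\subset\Bbbk((\mu))$ to $K$ by adjoining the normal components $t_i=\Xi_i\cdot n_i$ one at a time. The inductive assumption is that the $d-1$ coordinates of $\eta_i$ have been mapped into $\Bbbk[[\mu]]$, with constant terms algebraically independent over $\CC$. It holds for $i=0$.

The element $t_i$ is a root of $t\mapsto p_i(\eta_i+tn_i,\mu)$. Modulo $\mu$, the image of this polynomial keeps its degree and has nonzero discriminant. By Hensel's lemma it splits into linear factors over $\Bbbk[[\mu]]$. So the embedding extends to $t_i$, and it maps $\Xi_i$ into $\Bbbk[[\mu]]^d$. The constant term $\zeta_i$ of this vector has transcendence degree at least $d-1$ and satisfies $p_i(\zeta_i,0)=0$. If $i<k$, then $p_i(n_{i+1},0)\ne0$ shows that $\zeta_i$ is algebraic over its projection on $n_{i+1}^\perp$. That projection therefore has algebraically independent coordinates, which completes the induction.

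We have embedded $K$ in $\Bbbk((\mu))$. There $\mu$ has order one and is not a square. This contradicts Step~1.
\end{proof}

\section{The resolvent kernel and absence of clusters}\label{sec:kernel}

Let $\lambda_l$ be the eigenvalues of $P$, and put $\nu_\lambda=\lambda^{1-d}\sum_l\delta_{\lambda_l-\lambda}$. By \eqref{eq:window},
\begin{equation}\label{eq:nubound}
\nu_\lambda([s,s+1])\le C(1+|s|/\lambda)^{d-1},\qquad s\in\R,\quad\lambda\ge1 .
\end{equation}

\begin{proposition}\label{prop:nocluster}
If the periodic points form a null set, every vague limit of $\nu_\lambda$ as $\lambda\to\infty$ is a multiple of Lebesgue measure.
\end{proposition}

The proof occupies this section. We work along a sequence on which $\nu_\lambda\to\nu$, and pass to subsequences when needed. Norms and inner products of operators are those of the Hilbert--Schmidt class; inner products are linear in the first argument.

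\subsection{The semiclassical measure of the kernel}
Fix $\zeta\in\CC$ with $\kappa:=2\Im\zeta>0$. Fix a real even Schwartz function $\Psi$ with $\Psi(1)=1$ and $\widehat\Psi$ compactly supported. Put
\[
h=1/\lambda,\qquad H=h^2A,\qquad W=h^{(d-1)/2}\Psi(hP),\qquad K=h(H-1-h\zeta)^{-1}W .
\]
The operator $K$ is normal, and
\begin{equation}\label{eq:Keq}
HK=(1+h\zeta)K+hW,\qquad W(K-K^*)=i\kappa KK^* .
\end{equation}
Moreover $KK^*\le Ch^{d-1}w_h(P)$, where $w_h(\tau)=(1+||\tau|-\lambda|)^{-2}(1+h|\tau|)^{-d-2}$. Proposition~\ref{prop:window} gives
\begin{equation}\label{eq:Kbounds}
\|K\|+\|hLK\|\le C,\qquad\|W\|\le Ch^{-1/2},\qquad\limsup_{h\to0}\|\one_{Z_k(r)}K\|^2\le Cr^k\quad(k=1,2).
\end{equation}

For $q,q'\in C_c^\infty(\Omega\times\R^d)$, let $Q,Q'$ be their semiclassical quantizations, with kernels cut off to a compact subset of $\bigcup_j\Omega_j\times\Omega_j$. The kernel of $K$ is bounded in $L^2(\R^{2d})$, so it has a semiclassical measure \cite{GMMP,Z}. This is a positive matrix-valued measure $\mathbf M$ on pairs $(z,z')$ of points of $\Omega\times\R^d$, such that
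\[
\langle QKQ',K\rangle\longrightarrow\int q'(z')\tr\big(q(z)\,d\mathbf M(z,z')\big)
\]
for matrix-valued $q$ and scalar $q'$. Put $M=\tr\mathbf M$. The scalar measure of $K^*$ is the image of $M$ under the exchange of $z$ and $z'$.

By \eqref{eq:Kbounds} and interior ellipticity, no mass escapes in the first variable to $Z_1$ or to infinite momentum. The same bounds for $K^*$ handle the second variable. Hence $M$ has total mass $\lim\|K\|^2$. Since $KK^*=K^*K$, its two marginals coincide; we call them $M_*$. Also $\|(H-1)K\|=O(h^{1/2})$. Therefore $(a_j(\xi)-1)\mathbf M=0$, where $z=(x,\xi)$ and $x\in\Omega_j$.

\begin{lemma}\label{lem:ac}
On $\Omega_j\times\Sigma_j$, the measure $M_*$ is absolutely continuous with respect to $dx\,d\omega_j$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\Omega_j)$ be supported at distance greater than $T$ from $Z_1$. Choose an even Schwartz function $\phi_0\ge0$, not zero, with Fourier support in $[-T,T]$. The functions $w_h$ and $w_h*\phi_0$ are comparable, uniformly in $h$. By Lemma~\ref{lem:local}, $\psi KK^*\bar\psi\le C_Th^{d-1}\psi w_h(P_j)\bar\psi$. For $\beta\in C_c^\infty(\R^d)$ it follows that
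\[
\|\beta(hD)\psi K\|^2\le C_Th^{d-1}\iint|\beta(h\xi+h\xi')|^2\,|\widehat\psi(\xi')|^2\,\tr w_h\big(a_j(\xi)^{1/2}\big)\,d\xi\,d\xi' .
\]
Use polar coordinates in $\xi$ and dominated convergence in $\xi'$. The upper limit is at most $C_T\int|\psi|^2dx\int|\beta|^2d\omega_j$. Thus $M_*\le C_T\,dx\,d\omega_j$ at distance greater than $T$ from $Z_1$.
\end{proof}

In particular $M$ is carried by $X\times X$, and \eqref{eq:velocity} gives
\begin{equation}\label{eq:trv}
\tr\big((\partial_\xi a_j)\mathbf M\big)=vM .
\end{equation}

\subsection{Transport inside the cells}
\begin{lemma}\label{lem:interior}
For scalar $q,q'\in C_c^\infty(\Omega\times\R^d)$,
\begin{equation}\label{eq:transport}
\int(v\cdot\partial_xq-\kappa q)(z)\,q'(z')\,dM=-\kappa\int qq'\,dM_* .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Keq},
\[
h^{-1}\langle[H,Q]KQ',K\rangle=-i\kappa\langle QKQ',K\rangle+\Tr(Q'WQK)-\Tr(QWQ'K^*).
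\]
The symbol of $h^{-1}[H,Q]$ is $-i\,\partial_\xi a_j\cdot\partial_xq+O(h)$. By \eqref{eq:trv}, the left side tends to $-i\int(v\cdot\partial_xq)q'\,dM$.

On compact subsets of $\Omega_j$ and for small $h$, Lemma~\ref{lem:local} identifies $W$ with the Fourier multiplier $h^{(d-1)/2}\Psi(a_j(hD)^{1/2})$. Since $q$ and $q'$ are scalar, the symbol calculus shows that $Q'WQ$ and $QWQ'$ both differ from $QQ'W$ by $O(h\cdot h^{(d-1)/2}h^{-d/2})=O(h^{1/2})$ in Hilbert--Schmidt norm. By \eqref{eq:Keq}, the last two terms therefore sum to $i\kappa\Tr(QQ'KK^*)+o(1)$. This tends to $i\kappa\int qq'\,dM_*$.
\end{proof}

Use coordinates $(\sigma,t)$ on $X$, where $0<t<\ell(\sigma)$ is the time since the start of $\sigma$. In these coordinates $v\cdot\partial_x=\partial_t$. One solution of \eqref{eq:transport} is the measure $M_0$ under which $z'=(\sigma',t')$ has distribution $M_*$ and $z=(\sigma',t)$ has density $\kappa e^{-\kappa(t-t')}$ on $t'<t<\ell(\sigma')$. The difference $M-M_0$ is annihilated by $\partial_t+\kappa$. Hence
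\begin{equation}\label{eq:decomp}
M=M_0+e^{-\kappa t}\,dt\,F(d\sigma,dz')
\end{equation}
for a Radon measure $F$. Locally in $(\sigma,z')$, the measure $M_0$ vanishes for small $t$, so $F\ge0$.

The total mass of $F$ is finite. Indeed, \eqref{eq:decomp} gives $\int\ell\,dF<\infty$, so only short segments need attention. The endpoints of a segment lie on two different hyperplanes. By \eqref{eq:geom}, a segment with $\ell\le r$ lies over $Z_2(Cr)$ when $r$ is small. Then \eqref{eq:Kbounds} gives $\int_{\ell\le r}\ell\,dF\le Cr^2$, and so $F\{r/2<\ell\le r\}\le Cr$. These bounds are summable over dyadic $r$.

\subsection{Flux balance at the facets}
Let $F_0$ be the image of $\kappa e^{-\kappa(\ell(\sigma')-t')}\,dM_*(z')$ under $z'\mapsto(\sigma(z'),z')$. It is the flux of $M_0$ through the ends of the segments. The maps $\pi_\pm$ act on pairs $(\sigma,z')$ through the first variable.

\begin{lemma}\label{lem:flux}
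As measures on $Y\times X$,
\begin{equation}\label{eq:flux}
(\pi_-)_*F=(\pi_+)_*\big(e^{-\kappa\ell}F+F_0\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $q'$. Let $\psi$ be real, smooth and supported in a small ball about a point of a facet $f$. We take the ball to be away from all other hyperplanes and from the spatial support of $Q'$. Let $\beta(\eta)$ be a function of the tangential momentum whose Fourier transform is smooth and compactly supported. Its quantization $\beta_h$ is an average of tangential translations of size $O(h)$. By (V1) and (V2), the operator $R=\psi\beta_h$ and its adjoint preserve $\V$ for small $h$, and
\[
[L,R]=L(\nabla\psi)\beta_h,\qquad[L,R^*]=\beta_h^*L(\nabla\psi).
\]

Put $u=KQ'$. For small $h$, Lemma~\ref{lem:local} gives $RWQ'=R^*WQ'=0$. Compute $h^{-1}(\langle Ru,Hu\rangle-\langle Hu,R^*u\rangle)$ first from \eqref{eq:Keq} and then from the quadratic form. The result is
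\[
-i\kappa\langle Ru,u\rangle=\langle L(\nabla\psi)\beta_hu,hLu\rangle-\langle hLu,\beta_h^*L(\nabla\psi)u\rangle .
\]
Functions of the distance to the plane of $f$ commute with $\beta_h$. By \eqref{eq:Kbounds}, the layer of width $r$ about this plane contributes $O(r^{1/2})+o(1)$ to each inner product. Outside the layer the limits are given by $\mathbf M$. The symbol of $hL$ is $iL_j(\xi)$, and
\[
L_j(\xi)^*L_j(\nabla\psi)+L_j(\nabla\psi)^*L_j(\xi)=\nabla\psi\cdot\partial_\xi a_j(\xi).
\]
Let $h\to0$ and then $r\to0$. With \eqref{eq:trv} we obtain
\[
\int(v\cdot\nabla\psi-\kappa\psi)\,\beta(\eta)\,|q'(z')|^2\,dM=0 .
\]

Insert \eqref{eq:decomp} and integrate along each segment. The integrand is a derivative in $t$, so only endpoint terms remain. The term of $M_0$ at $z=z'$ vanishes because $\psi q'=0$. What is left is \eqref{eq:flux} tested against $\psi\beta|q'|^2$. These test functions determine a finite measure on $Y\times X$.
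\end{proof}

\begin{lemma}\label{lem:forward}
The measure $M$ is carried by $\{(z,z'):z'\prec z\}$.
\end{lemma}

\begin{proof}
This is clear for $M_0$. Let $U$ be the set of $(y,z')\in Y\times X$ for which no chain $\sigma(z')\to\dots\to\sigma$, with zero or more arrows, has $\pi_+\sigma=y$. Put $U_\pm=\pi_\pm^{-1}U$. Then $U_-$ consists of the pairs $(\sigma,z')$ such that no chain with at least one arrow leads from $\sigma(z')$ to $\sigma$. Also $U_+\subset U_-$ and $F_0(U_+)=0$. By \eqref{eq:flux},
\[
F(U_-)=\int_{U_+}e^{-\kappa\ell}\,dF\le\int_{U_-}e^{-\kappa\ell}\,dF .
\]
Since $F$ is finite and $\ell>0$, this forces $F(U_-)=0$.
\end{proof}

Branches that make infinitely many reflections in finite time are not excluded in this argument. The finiteness of $F$ takes the place of a nonblocking hypothesis.

\subsection{Proof of Proposition~\ref{prop:nocluster}}
By Lemmas~\ref{lem:ac} and~\ref{lem:forward}, $M$ is carried by the set of pairs with $z'\prec z$ and $z'$ not periodic. By transitivity, this set is disjoint from its image under the exchange of $z$ and $z'$. So the measure $M$ of $K$ and the measure $M'$ of $K^*$ are mutually singular.

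Given $\epsilon>0$, choose a smooth compactly supported symbol $0\le b\le1$ with $\int(1-b)^2dM+\int b^2dM'<\epsilon^2$. Let $\mathcal B$ be its quantization acting on kernels. Since $M$ carries all the mass of $K$,
\[
|\langle K,K^*\rangle|\le\|(1-\mathcal B)K\|\,\|K^*\|+\|K\|\,\|\mathcal B^*K^*\|\le C\epsilon+o(1).
\]
Thus $\Tr K^2=\langle K,K^*\rangle\to0$. On the other hand, by \eqref{eq:nubound},
\[
\Tr K^2=\int\frac{\Psi(1+hs)^2}{(2s+hs^2-\zeta)^2}\,d\nu_\lambda(s)\longrightarrow\int\frac{d\nu(s)}{(2s-\zeta)^2}.
\]
The last integral therefore vanishes for every $\zeta$ in the upper half-plane. Hence the function $\int\big((s-\zeta)^{-1}-s(1+s^2)^{-1}\big)d\nu(s)$ is constant. By Stieltjes inversion, $\nu$ is a multiple of Lebesgue measure. \qed

\section{The sharp asymptotics}\label{sec:sharp}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix a small $T$ and put $\chi_T(s)=\one_{(-\infty,0]}(s)-\int_{-\infty}^{-s}\phi_T$. This function decays rapidly, and it is continuous and odd on $\R\setminus\{0\}$. From the definition of $N_T$,
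\[
\lambda^{1-d}\big(N(\lambda)-N_T(\lambda)\big)=\int\chi_T\,d\nu_\lambda+o(1).
\]
The right side is bounded by \eqref{eq:nubound}. With Proposition~\ref{prop:smooth}, this gives $N(\lambda)=c_0\lambda^d+O(\lambda^{d-1})$.

Now assume (S). By Theorem~\ref{thm:nonperiodic} and Proposition~\ref{prop:nocluster}, every limit of $\nu_\lambda$ is a multiple of Lebesgue measure. Such a measure has no atom at zero and annihilates $\chi_T$. So $N-N_T=o(\lambda^{d-1})$ for each fixed $T$. Proposition~\ref{prop:smooth} yields
\[
\limsup_{\lambda\to\infty}\lambda^{1-d}\big|N(\lambda)-c_0\lambda^d-c_1\lambda^{d-1}\big|\le CT .
\]
Letting $T\to0$ proves \eqref{eq:main}. \qed

\subsection{Proof of Theorem~\ref{thm:crystal}}
Take $Lu=C^{1/2}\varepsilon(u)$ on the space of $u\in H^1(\OO)$ that vanish on the clamped faces, and absorb the density. Korn's inequality gives (V1) and (V3), and (V2) is immediate. We check (S).

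\emph{Case \textup{(a)}.} The ternary sextic $\det a$ has no real zero other than $0$. Suppose that $p^2$ divides it, with $p$ irreducible over $\CC$. A complex linear form in three variables has a nonzero real zero, so $\deg p\ge2$. Since $\bar p^{\,2}$ also divides $\det a$, the degree forces $p$ to be real up to a constant. A real cubic has a nonzero real zero. So $p$ is a multiple of a positive definite quadratic form. Thus (a) says exactly that $\det a$ is squarefree, and this implies (S).

\emph{Case \textup{(b)}.} We may take $\rho=1$. In the crystal axes,
\[
a(\xi)=c_{44}|\xi|^2I+(c_{12}+c_{44})\xi\xi^T+\delta\operatorname{diag}(\xi_1^2,\xi_2^2,\xi_3^2),\qquad\delta=c_{11}-c_{12}-2c_{44}.
\]
If $\delta=0$, the medium is isotropic and its eigenvalues are quadratic forms. Let $\delta\ne0$. A repeated quadratic factor of a sextic is unique up to a constant. It would therefore be invariant under the cubic group, and so be a multiple of $\xi_1^2+\xi_2^2+\xi_3^2$. But on the complex zero set of this form,
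\[
\det a(\xi)=\delta^2(c_{11}+2c_{12}+c_{44})\,\xi_1^2\xi_2^2\xi_3^2 .
\]
Positive definiteness gives $c_{11}+2c_{12}>0$ and $c_{44}>0$, so this does not vanish identically, and (a) holds. Having a repeated factor is an algebraic condition on the coefficients of a form. This example therefore also proves the last assertion of the theorem.

\emph{Case \textup{(c)}.} Again take $\rho=1$, and put $r^2=\xi_1^2+\xi_2^2$. The characteristic polynomial is the product of $\mu-c_{66}r^2-c_{44}\xi_3^2$ and a quadratic in $\mu$ with constant term
\[
c_{11}c_{44}r^4+\big(c_{11}c_{33}+c_{44}^2-(c_{13}+c_{44})^2\big)r^2\xi_3^2+c_{33}c_{44}\xi_3^4 .
\]
This positive form is a product of two irreducible quadratic forms. They are proportional only if the middle coefficient is $2c_{44}\sqrt{c_{11}c_{33}}$. That happens only if $\sqrt{c_{11}c_{33}}$ equals $c_{13}+2c_{44}$ or $-c_{13}$. The first possibility is excluded by (c), and the second by positive definiteness.

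It remains to prove \eqref{eq:bf}. Let $f$ be a free facet or an interface. The tangential Fourier transform decomposes $P_f^2$ into ordinary differential operators $A_\eta$, and $A_\eta\ge c|\eta|^2$ by Korn's inequality. Let $A_\eta^0$ be the same operator with the condition $u(0)=0$ added. Let $\Gamma(z)$ send a point force at $0$ to the solution it generates for $A_\eta-z$. Krein's formula reads
\[
(A_\eta-z)^{-1}-(A_\eta^0-z)^{-1}=\Gamma(z)g_f(\eta,z)^{-1}\Gamma(\bar z)^*,\qquad\Gamma(\bar z)^*\Gamma(z)=\partial_zg_f(\eta,z).
\]
This operator has rank three and trace $\partial_z\log\det g_f$. Integration around the spectrum shows that $e^{-A_\eta}-e^{-A_\eta^0}$ has trace norm $O(e^{-c|\eta|^2})$, and that
\[
\Tr\big(e^{-A_\eta}-e^{-A_\eta^0}\big)=\frac1\pi\int_0^\infty e^{-z}\,\Im\log\det g_f(\eta,z+i0)\,dz .
\]

By homogeneity, the phase in the integrand depends only on $\eta/\sqrt z$. Integrate with respect to $(2\pi)^{1-d}d\eta$, and apply Lemma~\ref{lem:facet} with $G(\tau)=e^{-\tau^2}$. The factor $\int_0^\infty e^{-z}z^{(d-1)/2}dz$ appears on both sides, and we get
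\[
b_f-\sum_jb_j^0=J[g_f].
\]
Here $b_j^0$ is the coefficient of the clamped half-space filled with material $j$. It is the same for the two sides of the plane, by the symmetry $x\mapsto-x$. For the whole space filled with material $j$ the surface coefficient is zero, so the same identity gives $-2b_j^0=J[g_j]$. This proves \eqref{eq:bf}. \qed

\subsection{Proof of Theorem~\ref{thm:maxwell}}
Regard the electric field as a one-form. A linear change of coordinates reduces the permittivity to the identity. Let $\Theta$ be the resulting inverse permeability. Take $Lu=(\Theta^{1/2}\curl u,\dv u)$ on $\V=H_0(\curl;\OO)\cap H(\dv;\OO)$. Conditions (V1) and (V2) are immediate. This space embeds in $H^{1/2}(\OO)$ for a bounded Lipschitz domain \cite{C}, which gives (V3).

The orthogonal decomposition of $L^2$ into $\nabla H^1_0$ and the divergence-free fields reduces $A$. Up to a constant, the Maxwell counting function is therefore $N$ minus the counting function of the scalar Dirichlet Laplacian. The characteristic polynomial of the symbol is $(\mu-|\xi|^2)p(\xi,\mu)$, with
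\[
p(\xi,0)=|\xi|^2\;\xi\cdot(\operatorname{adj}\Theta)\xi .
\]
This is squarefree unless $\Theta$ is scalar, and in that case all eigenvalues are quadratic forms. So Theorem~\ref{thm:main} applies to both counting functions.

In vacuum, reflection identifies the model at a wall with two scalar Dirichlet problems and one scalar Neumann problem. Their surface coefficients are $-1/(16\pi)$, $-1/(16\pi)$ and $1/(16\pi)$. After one scalar Dirichlet problem is subtracted, the surface term is zero and the bulk coefficient is $2/(6\pi^2)$. \qed

\section{A polygonal system with eigenvalue clusters}\label{sec:counter}

We prove Theorem~\ref{thm:counter}. We build a ring of homogeneous triangles that plane waves cross without reflection, and around which all of them gain the same phase.

\subsection{B\'ezout matrices}
Let $\mathcal T$ be the space of real trigonometric polynomials of degree at most two in a variable $\alpha$. A prime denotes $\partial_\alpha$. Put $e(\alpha)=(\cos\frac\alpha2,\sin\frac\alpha2,\cos\frac{3\alpha}2,\sin\frac{3\alpha}2)^T$. For $f,g\in\mathcal T$ there is a unique real symmetric $4\times4$ matrix $[f,g]$ such that
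\begin{equation}\label{eq:bez}
e(\beta)^T[f,g]\,e(\alpha)=\frac{f(\alpha)g(\beta)-f(\beta)g(\alpha)}{2\sin\frac{\alpha-\beta}2},\qquad\alpha,\beta\in\CC .
\end{equation}
This follows by polynomial division in $e^{i\alpha}$ and $e^{i\beta}$. At $\beta=\alpha$ the right side is $f'g-fg'$. From \eqref{eq:bez} we read off
\begin{equation}\label{eq:cyclic}
\big(f(\alpha)[g,k]+g(\alpha)[k,f]+k(\alpha)[f,g]\big)e(\alpha)=0,\qquad f,g,k\in\mathcal T .
\end{equation}
If $f$ has four simple zeros $\alpha_1,\dots,\alpha_4$ modulo $2\pi$, real or not, then the vectors $e(\alpha_j)$ form a basis of $\CC^4$, and
\begin{equation}\label{eq:diag}
e(\alpha_i)^T[f,g]\,e(\alpha_j)=\delta_{ij}f'(\alpha_j)g(\alpha_j).
\end{equation}
In particular $[f,f']$ is positive definite when these four zeros are real.

\subsection{The medium}
For $s\in\R$ put
\[
f_s(\alpha)=\big(\cos\alpha-\tfrac12\cos s\big)^2-\tfrac1{16},\qquad\theta(\alpha)=\frac1{2\pi}\int_0^{2\pi}f_s(\alpha)\,ds=\cos^2\alpha+\tfrac1{16}.
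\]
Each $f_s$ has four simple real zeros. Their mean $\theta$ has four simple nonreal zeros. In the positively oriented coordinates $(s,y)$ given by $x=(1-y)(\cos s,\sin s)$, define
\[
\Phi(x)=\int_0^sf_t\,dt+yf_s'\in\mathcal T .
\]
This function increases by $2\pi\theta$ when $x$ goes once around the origin. Its derivatives $\Phi_k=\partial\Phi/\partial x_k$ are single-valued, and so is $V(x,\alpha)=(\Phi/\theta)'$. On the unit circle, $[\Phi_1,\Phi_2]=[f_s,f_s']>0$. Since $f_s$ and $\theta$ are even,
\[
V(x,0)=yf_s''(0)/\theta(0)=y(\cos s-2)/\theta(0).
\]
This vanishes exactly on the unit circle.

Choose a polygonal annulus $\OO$ containing the unit circle, so thin that $[\Phi_1,\Phi_2]>0$ on $\overline\OO$. Triangulate it and apply repeated midpoint subdivision. The piecewise affine interpolants of $\Phi$ converge to $\Phi$ in $W^{1,\infty}$, and they have exactly the same increment $2\pi\theta$. We replace $\Phi$ by a sufficiently fine interpolant. Then $\rho=[\Phi_1,\Phi_2]$ is constant and positive definite on each triangle. There is also an interior point $x^0$ of a triangle such that $V(\cdot,0)$ does not take the value $V_0=V(x^0,0)$ on $\partial\OO$.

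The symmetric matrix function $\mathcal M=[\theta,\Phi]$ is Lipschitz. It is single-valued because $[\theta,\theta]=0$. Define
\[
\DD=-i\big((\partial_2\mathcal M)\partial_1-(\partial_1\mathcal M)\partial_2\big).
\]
The field $(\partial_2\mathcal M,-\partial_1\mathcal M)$ is divergence-free, so $\DD$ is symmetric on $H^1_0(\OO;\CC^4)$. Our operator $A$ is that of the form $\mathcal E(u,w)=\langle\rho^{-1}\DD u,\DD w\rangle$ on $H^1_0(\OO;\CC^4)$, in $L^2$ with weight $\rho$. Its coefficients are real and constant on each triangle.

To prove coercivity, let $\alpha_j$ be the zeros of $\theta$, and write $u=\sum_ju_je(\alpha_j)$. Fix $j$ and put $w_k=\Phi_k(\alpha_j)$. By \eqref{eq:diag},
\[
e(\alpha_j)^T\DD u=-i\theta'(\alpha_j)(w_2\partial_1u_j-w_1\partial_2u_j).
\]
Taking $\beta=\bar\alpha_j$ in \eqref{eq:bez} gives $\Im(w_1\bar w_2)=\sinh(\Im\alpha_j)\,e(\alpha_j)^*\rho\,e(\alpha_j)$. This number is nonzero and has the same sign on all triangles. Consequently
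\[
\frac{|w_2\partial_1u_j-w_1\partial_2u_j|^2}{|\Im(w_1\bar w_2)|}\ge c|\nabla u_j|^2\pm2\Im\big(\partial_1u_j\,\overline{\partial_2u_j}\big),
\]
with one sign throughout $\OO$. The last term has integral zero for $u_j\in H^1_0(\OO)$. Hence $\mathcal E(u,u)\ge c\|\nabla u\|^2$. The same formulas show that the symbol of $\DD$ is injective. Conditions (V1)--(V3) follow.

\subsection{Quasimodes}
Let $\lambda$ be a positive integer. For real $\alpha$, the function $e^{i\lambda\Phi(x)(\alpha)/\theta(\alpha)}e(\alpha)$ is single-valued and Lipschitz on $\OO$. Identity \eqref{eq:cyclic}, applied to $\Phi_1,\Phi_2,\theta$, shows that it solves $\DD u=\lambda\rho u$.

Take $g_0\in C_c^\infty((-2\alpha_0,2\alpha_0))$ equal to one on $[-\alpha_0,\alpha_0]$. For a complex vector $t=(t_k)_{|k|\le\delta\lambda}$ put
\[
g(\alpha)=g_0(\alpha)\sum_kt_ke^{i\pi k\alpha/\alpha_0},\qquad U_t(x)=\int e^{i\lambda(\Phi/\theta-V_0\alpha)}g(\alpha)e(\alpha)\,d\alpha .
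\]
Then $\DD U_t=\lambda\rho U_t$ and $\|g\|^2\ge2\alpha_0|t|^2$. In each term, the $\alpha$-derivative of the phase is
\begin{equation}\label{eq:phase}
\lambda\big(V(x,\alpha)-V_0+O(\delta/\alpha_0)\big).
\end{equation}
We take $\alpha_0$ small, and then $\delta/\alpha_0$ small, both independent of $\lambda$. Integration by parts gives $U_t=O(\lambda^{-\infty})|t|$ in a fixed neighborhood of $\partial\OO$. Choose $\chi\in C_c^\infty(\OO)$ equal to one outside this neighborhood, and put $u_t=\chi U_t$. Then
\[
r_t:=\DD u_t-\lambda\rho u_t=O(\lambda^{-\infty})|t|\quad\text{in }L^2 .
\]

We claim that $\|u_t\|^2\ge c\lambda^{-1}|t|^2$. On the triangle containing $x^0$, the function $\Phi/\theta$ is affine in $x$, with gradient $\xi(\alpha)=(\Phi_1,\Phi_2)/\theta$. We have $\xi'(0)\ne0$, because $\xi_1'\xi_2-\xi_1\xi_2'=\theta^{-2}e^T\rho\,e>0$. Extend the formula for $U_t$ from this triangle to the whole plane, and restrict it to a line parallel to $\xi'(0)$. By Plancherel's theorem in the variable $\xi(\alpha)\cdot\xi'(0)$, its squared $L^2$ norm on the line is at least $c\lambda^{-1}\|g\|^2$.

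Now fix a small disk about $x^0$ inside the triangle, and consider lines passing close to $x^0$. If $\alpha_0$ and $\delta/\alpha_0$ are small enough, \eqref{eq:phase} has modulus at least $c\lambda|x-x^0|$ on the parts of these lines outside the disk. Those parts contribute $O(\lambda^{-\infty})|t|^2$. Integrating over the lines proves the claim.

For $w\in H^1_0$, the symmetry of $\DD$ gives
\[
\mathcal E(u_t,w)-\lambda^2\langle\rho u_t,w\rangle=\lambda\langle r_t,w\rangle+\langle\rho^{-1}r_t,\DD w\rangle .
\]
Hence $\|(A+1)^{-1/2}(A-\lambda^2)u_t\|=O(\lambda^{-\infty})\|u_t\|$ on a space of dimension at least $\delta\lambda$. If $\tau\ge0$ and $|\tau-\lambda|\ge1/\lambda$, then $|\tau^2-\lambda^2|(\tau^2+1)^{-1/2}\ge1/\lambda$. For large $\lambda$, the spectral projection of $P$ on $(\lambda-1/\lambda,\lambda+1/\lambda)$ is therefore injective on this space. This proves \eqref{eq:cluster}.

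Finally, pass to the barycentric subdivision. Map each small triangle affinely onto one reference triangle, matching vertices by their type. Collect the restrictions of $u$ into one vector function on the reference triangle, and absorb the constant weights. The continuity and Dirichlet conditions become a constant linear condition on the trace at each side. The resulting system has constant coefficients and is unitarily equivalent to $A$. \qed

\section{Relation to earlier work and analytic inputs}

The closest earlier results are those of Vassiliev \cite{V84,V86}, and we claim nothing new for a homogeneous isotropic elastic body. Ivrii \cite{I84,I19} treats elliptic systems in great generality; his two-term theorems are also conditional on the behavior of the rays. For the scalar Laplacian in the plane, the periodicity hypothesis is the subject of the recent preprint \cite{Pl}. For Maxwell's equations, the leading term in Lipschitz domains is due to Birman and Solomyak \cite{BS}, and smooth cavities were studied by Safarov \cite{Sa}. What is added here is an unconditional law in the presence of acoustic axes, nonconvex slowness surfaces and interfaces, together with Theorem~\ref{thm:counter}.

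Several techniques come from earlier work. The window bound by dilation in Lemma~\ref{lem:cone} follows Park \cite{Pa}. Adapting the propagation time to the distance from the singular set is Seeley's method \cite{Se}. Testing semiclassical measures with tangential operators at a boundary or interface goes back to G\'erard--Leichtnam \cite{GL} and Miller \cite{Mi}. Glutsyuk \cite{Gl} excludes open sets of periodic billiard orbits by continuing them to complex isotropic directions; Step~2 of Theorem~\ref{thm:nonperiodic} is an argument of this kind. The expression of the surface coefficient through a one-dimensional spectral shift is that of \cite{V84,SV}. The positivity in \eqref{eq:diag} is Hermite's criterion \cite{KN}, and \eqref{eq:cyclic} is the B\'ezoutian determinantal representation of a rational plane curve \cite{LKMV}.

The results used without proof are Korn's inequality in Lipschitz domains, Costabel's embedding, Krein's resolvent formula, Hensel's lemma, and the interior semiclassical calculus, including the existence of semiclassical measures.

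\begin{thebibliography}{GMMP}

\bibitem[BS]{BS} M. Sh. Birman and M. Z. Solomyak, \emph{Weyl asymptotics of the spectrum of the Maxwell operator for domains with a Lipschitz boundary}, Vestnik Leningrad Univ. Math. \textbf{20} (1987), no.~3.

\bibitem[CFLV]{CFLV} M. Capoferri, L. Friedlander, M. Levitin and D. Vassiliev, \emph{Two-term spectral asymptotics in linear elasticity}, J. Geom. Anal. \textbf{33} (2023), article 242.

\bibitem[C]{C} M. Costabel, \emph{A remark on the regularity of solutions of Maxwell's equations on Lipschitz domains}, Math. Methods Appl. Sci. \textbf{12} (1990), 365--368.

\bibitem[DMO]{DMO} M. Dupuis, R. Mazo and L. Onsager, \emph{Surface specific heat of an isotropic solid at low temperatures}, J. Chem. Phys. \textbf{33} (1960), 1452--1461.

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. \textbf{71} (1993), 559--607.

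\bibitem[GMMP]{GMMP} P. G\'erard, P. Markowich, N. Mauser and F. Poupaud, \emph{Homogenization limits and Wigner transforms}, Comm. Pure Appl. Math. \textbf{50} (1997), 323--379.

\bibitem[Gl]{Gl} A. Glutsyuk, \emph{On odd-periodic orbits in complex planar billiards}, J. Dyn. Control Syst. \textbf{20} (2014), 293--306.

\bibitem[I84]{I84} V. Ivrii, \emph{Precise Spectral Asymptotics for Elliptic Operators Acting in Fiberings over Manifolds with Boundary}, Lecture Notes in Math. 1100, Springer, 1984.

\bibitem[I19]{I19} V. Ivrii, \emph{Microlocal Analysis, Sharp Spectral Asymptotics and Applications}, Springer, 2019.

\bibitem[KN]{KN} M. G. Krein and M. A. Naimark, \emph{The method of symmetric and Hermitian forms in the theory of the separation of the roots of algebraic equations}, Linear Multilinear Algebra \textbf{10} (1981), 265--308.

\bibitem[LKMV]{LKMV} M. S. Liv\v sic, N. Kravitsky, A. S. Markus and V. Vinnikov, \emph{Theory of Commuting Nonselfadjoint Operators}, Kluwer, 1995.

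\bibitem[Mi]{Mi} L. Miller, \emph{Refraction of high-frequency waves density by sharp interfaces and semiclassical measures at the boundary}, J. Math. Pures Appl. \textbf{79} (2000), 227--269.

\bibitem[Pa]{Pa} J. Park, \emph{Edge spectral invariants and second-order Steklov asymptotics for the regular tetrahedron}, arXiv preprint, November 2026.

\bibitem[Pl]{Pl} \emph{Ivrii's conjecture and the two-term Weyl law in the plane}, preprint, arXiv:2612.30032.

\bibitem[Sa]{Sa} Yu. G. Safarov, \emph{Asymptotic behavior of the spectrum of the Maxwell operator}, J. Soviet Math. \textbf{27} (1984).

\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.

\bibitem[Se]{Se} R. Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. \textbf{29} (1978), 244--269.

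\bibitem[V84]{V84} D. G. Vasil'ev, \emph{Two-term asymptotics of the spectrum of a boundary-value problem under an interior reflection of general form}, Funct. Anal. Appl. \textbf{18} (1984), 267--277.

\bibitem[V86]{V86} D. G. Vasil'ev, \emph{Two-term asymptotic behavior of the spectrum of a boundary value problem in the case of a piecewise smooth boundary}, Dokl. Akad. Nauk SSSR \textbf{286} (1986), 1043--1046.

\bibitem[W]{W} H. Weyl, \emph{Das asymptotische Verteilungsgesetz der Eigenschwingungen eines beliebig gestalteten elastischen K\"orpers}, Rend. Circ. Mat. Palermo \textbf{39} (1915), 1--49.

\bibitem[Z]{Z} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
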